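# Approximating the Codimension of a Variety via Analytic Continuation, Resultants and Worst-Case Polynomial System Solving

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a randomized algorithm that solves any system of $n$ homogeneous polynomial equations in $n+1$ complex variables up to residual $\varepsilon$, in time polynomial in the input size and in $\log(1/\varepsilon)$. If the roots are simple, it approximates a nearly uniformly random root. The guarantee holds for *every* input. Earlier polynomial bounds were for random systems, as in Smale's 17th problem, or grew polynomially in $1/\varepsilon$.

We use this algorithm to approximate the codimension of an arbitrary projective variety, given by equations of degree at most $d$, within a factor $d$ in randomized polynomial time. Under the Unique Games Conjecture, this factor is optimal already for monomials. We also obtain constant-factor approximations to geometric rank, partition rank and strength in every fixed order.

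# 1 Introduction

Dimension is the first invariant one attaches to the solutions of a polynomial system, and many quantities in theoretical computer science are dimensions in disguise. The rank of a matrix, the size of a smallest vertex cover and the geometric rank of a tensor are all codimensions of varieties cut out by explicit homogeneous equations.

In this paper we approximate the codimension of an arbitrary such variety. Our starting point is the work of Allen-Zhu, Garg, Li, Oliveira and Wigderson [2] on orbit closures under the left-right action. They decide a purely algebraic question numerically, using two ingredients. The first is an operator-scaling algorithm with running time polynomial in $\log(1/\varepsilon)$. The second is an exponential gap between yes and no instances, which comes from an integer-valued invariant of polynomial degree. Their open problems ask for further settings with this dependence on the error, and for algorithms that reach tensors.

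We show that both ingredients have counterparts for general polynomial systems, where there is no convexity and the natural invariant has exponential degree.

On the numerical side, we follow a random solution path of a homotopy in polynomially many steps, however badly the system is conditioned.

On the algebraic side, our invariant is the resultant. It only guarantees a doubly exponentially small gap. However, it is a product over exponentially many roots, and a random root sees a singly exponential gap.

Section 1.1 describes the solver and Section 1.2 the approximation of codimension. Section 1.3 gives applications to tensors, and Section 1.4 treats overdetermined systems. Section 2 explains the proofs.

## 1.1 Polynomial system solving

By Bézout's theorem, any $n$ forms (homogeneous polynomials) in $n+1$ variables have a common root in $\mathbb P^n(\mathbb C)$. Typically there are $D=d_1\cdots d_n$ roots, where $d_i$ are the degrees. Algorithms that find all of them, such as Renegar's [23], necessarily take exponential time.

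Smale's 17th problem [25] asks for *one* root in polynomial time on average over random systems. Following Shub and Smale [24], it was solved by Beltrán and Pardo [4] with randomization and by Lairez [22] without. Structured random systems are treated in [6].

For an arbitrary input, the closest result is the smoothed analysis of Bürgisser and Cucker [5]. Their running time is polynomial in the inverse size of a random perturbation. This yields residual $\varepsilon$ in time polynomial in $1/\varepsilon$. We improve the dependence exponentially.

**Theorem M1** (informal). *Given any $n$ forms $F_i$ in $n+1$ variables, a randomized algorithm finds $z\ne0$ with $|F_i(z)|\le\varepsilon\|z\|^{d_i}$ for all $i$, in time polynomial in the input size and $\log(1/\varepsilon)$. If the system has $D$ distinct roots, it finds a point $\varepsilon$-close to a nearly uniformly random root.*

The running time counts bit operations and involves no condition number. The forms may be given by lists of monomials, by formulas or by determinants.

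## 1.2 Codimension of projective varieties

Let $f_1,\dots,f_m$ be forms of degree at most $d$ in $n$ variables. Let $c$ be the codimension of their common zero set in $\mathbb C^n$, that is, the height of the ideal they generate. Computing dimension exactly is NP-hard. See Koiran [20] for its complexity, and Andrews, Garg and Schost [3] for recent upper bounds on polynomial system solvability.

**Theorem M2** (informal). *A randomized polynomial-time algorithm outputs an integer $\widetilde c$ with $c\le\widetilde c\le d\cdot c$.*

We know of no earlier polynomial-time algorithm, for any $d\ge3$, whose approximation ratio depends only on $d$.

**Optimality.** Given a $d$-uniform hypergraph, take one monomial $\prod_{v\in e}X_v$ for each edge $e$. Then $c$ is the size of a smallest vertex cover. Approximating this within $d-1-\varepsilon$ is NP-hard for $d\ge3$ [14]. Under the Unique Games Conjecture, so is approximating it within $d-\varepsilon$ for $d\ge2$ [19]. Theorem M2 thus extends the classical $d$-approximation for vertex cover from monomial ideals to all homogeneous ideals, with no loss in the ratio.

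**Comparison with scaling.** Geodesically convex optimization [2, 7, 15] gives access to relaxations that search for weighted flags of linear subspaces, such as Derksen's $G$-stable rank [13]. For quadrics, linear subspaces capture codimension up to a constant factor, so we do not claim that a constant ratio is new for $d=2$. They no longer do so for cubics. If $Q$ is a nondegenerate quadric, the forms $QX_1,\dots,QX_n$ are linearly independent and have $c=1$. Yet every linear subspace on which they vanish has codimension at least $n/2$.

**Remark 1.1.** *Homogeneity is necessary. An inhomogeneous system in $k$ variables, padded with unused variables, either has codimension at most $k$ or has no solution. Distinguishing these cases is NP-hard.*

## 1.3 Ranks of tensors and forms

Let $T$ be a $k$-linear form over $\mathbb C$. Its *geometric rank* $\mathrm{GR}(T)$ is the codimension of $\{(x_1,\dots,x_{k-1}):T(x_1,\dots,x_{k-1},\cdot)=0\}$ [21]. Its *partition rank* $\mathrm{PR}(T)$ is the least number of summands in a decomposition of $T$ into products of two multilinear forms on complementary nonempty sets of arguments. Cohen and Moshkovitz [9] proved
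$$\mathrm{GR}(T)\le \mathrm{PR}(T)\le(2^{k-1}-1)\,\mathrm{GR}(T).$$

The *strength* of a form $f$ of degree $d\ge2$ is the least number of reducible forms that sum to $f$. If the partial derivatives of $f$ vanish simultaneously in codimension $c$, then the strength lies between $c/2$ and $(d-1)c$ [18].

Applying Theorem M2 to these two systems of equations gives the following.

**Corollary 1.2.** *In randomized polynomial time one can approximate geometric rank within $k-1$, partition rank within $(k-1)(2^{k-1}-1)$, and strength within $2(d-1)^2$.*

## 1.4 Side result: overdetermined systems

The proof of Theorem M2 also produces a point.

**Theorem M3** (informal). *If $c<n/d$, one can find $z\neq0$ with $|f_l(z)|\le\varepsilon\|z\|^{\deg f_l}$ for all $l$, in randomized time polynomial in the input size and $\log(1/\varepsilon)$. The number of equations is arbitrary.*

## 1.5 Open problems

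1. We approximate tensor ranks, but we do not decide exact null-cone membership for tensors, as asked in [2]. Can sampling roots help with that problem?
2. Can Theorem M2 be made deterministic for fixed $d$?
3. Does Theorem M1 extend to multihomogeneous systems? Aldi, Gharibian and Rudolph [1] propose these as a source of hard total search problems.
4. Is codimension approximable over finite fields? Our algorithm uses complex analysis throughout.

# 2 Techniques and proof overview

## 2.1 Most solution paths avoid singularities

We use the classical homotopy $G+sF$, where the roots of $G$ are known and $s$ moves along a random ray [27]. As in [4], we start from a random root.

The roots are the $D$ branches of an algebraic function of $s$. This function can have exponentially many singular points, but they are the zeros of a polynomial of degree only $O(n^2d)\cdot D$. We show that a zero of order $\nu$ affects at most $2\nu$ branches. An average branch therefore has polynomially many singularities, and a random ray misses them by an inverse-polynomial angle.

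Dedieu, Malajovich and Shub [11] used a similar average over branches to bound the curvature of central paths.

## 2.2 Long steps by extrapolation

Newton's method may only allow exponentially short steps. However, it computes the branch on a tiny disc to any desired accuracy. From these values we extrapolate, with a polynomial of high degree, across a constant fraction of the disc on which the branch is analytic.

Conditioning then affects only the degree and the working precision, and only through its logarithm. That logarithm is polynomial for most branches, because its sum over all branches is controlled by a resultant. High-order predictors with step size governed by the nearest singularity are used in practice; see Telen, Van Barel and Verschelde [28].

## 2.3 Multiplicity of the resultant

The resultant of $k$ forms of degree $d$ in $k$ variables has degree $kd^{k-1}$. We show that if the forms vanish in codimension $c$, then the resultant vanishes to order at least $(k-dc)\,d^{k-1}$.

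When they vanish on a linear subspace, this is a Hilbert–Mumford weight computation. In general we count dimensions of spaces of forms, in the style of the filtration method of Corvaja and Zannier [10]. The same threshold appears in the bounds of de Fernex, Ein and Mustață [12] on log canonical thresholds.

## 2.4 From roots to codimension

Restrict the input to a random $j$-dimensional subspace. Take $j-1$ random combinations of the equations, perturb them by an exponentially small amount, and sample a root. Then test whether *all* the equations nearly vanish there.

If $j\le c$, the relevant resultant is a nonzero integer, so few roots pass. Once $j$ reaches $dc+1$, the resultant is extremely small. The Poisson product formula then forces many roots to pass at this level or an earlier one.

Perturbed resultants go back to Canny [8]. Separating the roots that lie on a variety from the residual ones is also how Eklund, Jost and Peterson [16] compute Segre classes, by following all the paths.

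# 3 Preliminaries

Logarithms are base $2$. We write $\|\cdot\|$ for the maximum norm and its induced operator norm, and $\|P\|_1$ for the sum of the moduli of the coefficients of $P$. For $x\in\mathbb C^n$, put
$$\bar x=(x,1),\qquad \langle x\rangle=\|\bar x\|\ge1,\qquad \hat x=\bar x/\langle x\rangle .$$
A form $P$ of degree $e$ satisfies
$$|P(\hat x)|\le\|P\|_1,\qquad |P(\hat x)-P(\hat y)|\le 2e\|P\|_1\|x-y\|. \tag{3.1}$$

**Input model.** Input forms have positive degrees and coefficients in $\mathbb Z[\mathrm i]$. We are given their degrees, an integer $M\ge2$ bounding their $1$-norms, and an oracle that evaluates them exactly at Gaussian rational points. Derivatives are obtained by interpolation. Algorithms may draw uniformly random integers from any range.

## 3.1 Resultants

**Fact 3.1** ([17, Chapter 13], [29, Chapter 3]). *Let $P_1,\dots,P_{n+1}$ be forms in $X_1,\dots,X_{n+1}$ of degrees $e_1,\dots,e_{n+1}$.*

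*(a) $\operatorname{Res}(P_1,\dots,P_{n+1})$ is an integer polynomial in their coefficients. It is irreducible over $\mathbb C$, and homogeneous of degree $\prod_{j\ne i}e_j$ in $P_i$. It vanishes exactly when the forms have a common nonzero root, and it equals $1$ when $P_i=X_i^{e_i}$.*

*(b) (Poisson formula.) Let $R$ be the resultant of $P_1,\dots,P_n$ restricted to $X_{n+1}=0$, with $R=1$ if $n=0$. If $R\ne0$, the equations $P_1(\bar x)=\dots=P_n(\bar x)=0$ have a multiset $Z$ of $D=e_1\cdots e_n$ roots, and*
$$\operatorname{Res}(P_1,\dots,P_{n+1})=R^{e_{n+1}}\prod_{x\in Z}P_{n+1}(\bar x).$$

The following estimates are of a standard kind (compare [26]). All lemmas of this section are proved in Appendix A.

**Lemma 3.2.** *In the notation of Fact 3.1:*

*(a) $|\operatorname{Res}(P_1,\dots,P_{n+1})|\le\prod_i\|P_i\|_1^{\prod_{j\ne i}e_j}$.*

*(b) Suppose $R\ne0$, $A\ge1$, and $\|P_i\|_1\le A$ for $i\le n$. Then every form $P$ of degree $e$ satisfies*
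$$|\operatorname{Res}(P_1,\dots,P_n,P)|\le\big((n+1)A^n\big)^{eD}\prod_{x\in Z}|P(\hat x)|.$$

## 3.2 Random rays

Let $\Omega_N=\{1+\mathrm i j/N:0\le j<N\}$.

**Lemma 3.3.** *Let $\omega$ be uniform in $\Omega_N$, or in its complex conjugate.*

*(a) For $b\ne0$, the angle between $b$ and $\omega$ is at most $\theta$ with probability at most $4\theta+1/N$.*

*(b) Let $p$ be a polynomial of degree at most $e$ with $p(0)\ne0$. With probability at least $1-2e/N$, we have $|p(r\omega)|\ge|p(0)|(8N)^{-e}$ for all $r\ge0$.*

## 3.3 Local solving and extrapolation

Fix $n\ge1$, $d$ and $M$. For $S,B\ge1$ define
$$\Gamma=2nB\big(4d^2SM(2B)^d\big)^n,\qquad \rho(S,B)=\frac1{8\Gamma^2}.$$

**Lemma 3.4.** *Let $H(s,x)=P(\bar x)+sP'(\bar x)$, where $P,P'$ are systems of $n$ forms of degree at most $d$ and $1$-norm at most $M$. Suppose*
$$|s^*|\le2S,\qquad H(s^*,x^*)=0,\qquad \langle x^*\rangle\le B,\qquad |\det\partial_xH(s^*,x^*)|\ge1/B,$$
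*and let $0<\rho\le\rho(S,B)$. Whenever $|s-s^*|\le\rho^2$, the system $H(s,\cdot)$ has exactly one root $x(s)$ within distance $\rho$ of $x^*$. This root is holomorphic in $s$.*

*Given Gaussian rationals $s^*,s$ and a point within $\rho$ of $x^*$, one can compute $x(s)$ to accuracy $2^{-\beta}$ in time polynomial in $n,d,\log(1/\rho),\beta$ and the size of these data.*

**Lemma 3.5.** *Let $\varphi$ be holomorphic near the disc $|z|\le4$, with $\|\varphi\|\le B$ on that disc. Let $0<\gamma\le1/T$. Suppose $p$ is a polynomial map of degree less than $T$ that is within $\xi$ of $\varphi$ at $0,\gamma,\dots,(T-1)\gamma$. Then*
$$\|p(1)-\varphi(1)\|\le 2B\,3^{-T}+T\gamma^{-T}\xi .$$

# 4 Singularities of a random branch

Let $F_1,\dots,F_n$ be input forms in $X_1,\dots,X_{n+1}$, with $n\ge1$ and degrees $d_i\le d$. Put $D=\prod d_i$ and $q=2n^2d$. Define
$$G_i=X_i^{d_i}-X_{i+1}^{d_i},\qquad H_s=G+sF,$$
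$$J_s=\det\Big(\frac{\partial H_{s,i}}{\partial X_j}\Big)_{i,j\le n},\qquad W_s=X_{n+1}J_s,\qquad Q(s)=\operatorname{Res}(H_s,W_s).$$
The form $W_s$ has degree at most $nd$ in $X$ and at most $n$ in $s$. By Fact 3.1(a), $\deg Q\le qD$. If $Q(s)\ne0$, then $H_s$ has exactly $D$ roots, all simple and all of the form $\bar x$.

The roots $\zeta\in\mathbb C^n$ of $G$ are called *start roots*. They are obtained by letting each ratio $\bar\zeta_i/\bar\zeta_{i+1}$ be an arbitrary $d_i$-th root of unity. They satisfy $\langle\zeta\rangle=1$ and $|J_0(\bar\zeta)|=D$, and $G$ has no root with $X_{n+1}=0$. Hence $Q(0)$ is a nonzero integer.

A *regular branch* on an open set is a holomorphic map $s\mapsto x(s)$ with $H_s(\bar x(s))=0$ and $J_s(\bar x(s))\ne0$ throughout. Distinct regular branches on a disc never meet, by the implicit function theorem.

**Lemma 4.1.** *If an open disc contains $\nu$ zeros of $Q$, counted with multiplicity, then there are at least $D-2\nu$ regular branches on that disc.*

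No genericity is assumed here. In particular, $F$ may have roots of high multiplicity or components of positive dimension.

Fix an integer $S\ge1$, a rational $\delta\in(0,1)$, and an integer $N\ge10^4n^2dD/\delta$. Set $\eta=\delta/(5000q)$, so that $N\ge D/\eta$. Let $K$ be the least positive integer with $2S(1+\eta)^{-K}\le\rho(1,1)^2$. For $\omega\in\Omega_N$, put
$$s_k=\omega S(1+\eta)^{k-K}\qquad(0\le k\le K).$$
Finally, put $A=2+2SM$ and $A'=(ndA)^n$, and
$$\lambda=\log A'+nd\log\big((n+1)A^n\big)+q\log(8N),\qquad B=2^{\lceil 9K\lambda/\delta\rceil}.$$
Both $K$ and $\log B$ are polynomial in $n,d,\log(MSN)$ and $1/\delta$.

**Definition 4.2.** *A direction $\omega$ is* admissible *if $Q$ has no zero on the ray through $\omega$. Continuation along the ray then gives a bijection $\zeta\mapsto x(\omega,\zeta)$ from start roots to roots of $H_{\omega S}$.*

*A start root is* tame *for $\omega$ if its continuation $x(s)$ satisfies two conditions for every $k<K$:*

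- *it extends to a regular branch on the disc $\Delta_k=\{|s-s_k|<9\eta|s_k|\}$;*
- *$\langle x(s)\rangle\le B$ and $|J_s(\bar x(s))|\ge1/B$ whenever $|s-s_k|\le4\eta|s_k|$.*

**Lemma 4.3.** *For independent uniformly random $\omega$ and $\zeta$, with probability at least $1-\delta$, $\omega$ is admissible and $\zeta$ is tame.*

Lemmas 4.1 and 4.3 are proved in Appendix B.

# 5 Polynomial system solving: final theorem

---

**Algorithm 1** Following one branch

**Input:** $F,S,N,\delta$ as in Section 4, a direction $\omega$, a start root $\zeta$, and an accuracy parameter $\beta$.

1. Set $\rho=\rho(S,B)$, $T=\lceil\log(16B/\rho)\rceil$, $\gamma=\rho^2/(2ST)$ and $\xi=\rho\gamma^T/(4T)$.
2. Apply Lemma 3.4 at $(0,\zeta)$ with radius $\rho(1,1)$, to obtain $y_0$ within $\rho$ of $x(s_0)$.
3. For $k=0,\dots,K-1$:
   - starting from $y_k$, use Lemma 3.4 to compute $x(s_k+j\gamma\eta s_k)$ to accuracy $\xi$, for $0\le j<T$;
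   - interpolate these values at the nodes $j\gamma$ by a polynomial map $p$ of degree less than $T$;
   - let $y_{k+1}$ be $p(1)$, rounded to accuracy $\rho/2$.
4. Refine $y_K$ to accuracy $2^{-\beta}$ by Lemma 3.4, and return it.

Abort if a matrix to be inverted is singular, or if the time bound for tame inputs is exceeded.

---

**Theorem 5.1.** *Algorithm 1 runs in time $\mathsf{poly}(n,d,\log(MSN),1/\delta,\beta)$. For independent uniformly random $\omega$ and $\zeta$, with probability at least $1-\delta$, $\omega$ is admissible and the output is within $2^{-\beta}$ of $x(\omega,\zeta)$.*

*Proof.* By Lemma 4.3, it suffices to consider admissible $\omega$ and tame $\zeta$. We show by induction that $\|y_k-x(s_k)\|\le\rho$. For $k=0$ this holds because $|s_0|\le\rho(1,1)^2$.

By tameness, Lemma 3.4 applies at $(s_k,x(s_k))$. The nodes lie within $2ST\gamma=\rho^2$ of $s_k$, and the local solution there agrees with the branch on $\Delta_k$ by the identity theorem. The function $\varphi(z)=x(s_k+z\eta s_k)$ satisfies the hypotheses of Lemma 3.5, and $\varphi(1)=x(s_{k+1})$. The extrapolation error is therefore at most $\rho/8+\rho/4$. Rounding keeps the total error below $\rho$.

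The tameness bounds for $k=K-1$ also cover $s_K$, so the last step is valid. Finally, $K$, $T$, $\log(1/\xi)$ and the bit sizes of all nodes are polynomially bounded. ∎

For $n=0$ we regard every direction as admissible, and the algorithm returns the empty vector.

**Theorem M1.** *Let $F_1,\dots,F_n$ be input forms in $n+1$ variables of degrees $d_i\le d$, and let $\varepsilon,\delta\in(0,1)$. Each of the following tasks can be done in randomized time $\mathsf{poly}(n,d,\log M,\log(1/\varepsilon),1/\delta)$.*

*(a) With probability at least $1-\delta$, find $z\ne0$ with $|F_i(z)|\le\varepsilon\|z\|^{d_i}$ for all $i$.*

*(b) Suppose $F$ has exactly $D$ distinct roots in $\mathbb P^n$. Output a vector $z\neq 0$ that can be coupled with a uniformly random root so that, with probability at least $1-\delta$, a representative $z^*$ of that root satisfies $\|z-z^*\|\le\varepsilon\|z\|$.*

The deduction from Theorem 5.1 is in Appendix C.

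# 6 Multiplicity of the resultant

**Lemma 6.1.** *Let $F_1,\dots,F_k$ be forms of degree $d$ in $k$ variables. Suppose they vanish on an algebraic cone of codimension at most $c$, where $dc<k$. Then, for every system $E$ of $k$ forms of degree $d$, the polynomial $t\mapsto\operatorname{Res}(F+tE)$ is divisible by $t^{(k-dc)d^{k-1}}$.*

The proof is in Appendix D. We will use the case $k=dc+1$, where the order of vanishing is a $1/k$ fraction of the degree of the resultant.

# 7 Final algorithm for codimension

Let $f_1,\dots,f_m$ be input forms of degree at most $d$ in $n$ variables. Replace each $f_l$ by the forms $X_i^{d-\deg f_l}f_l$ for $i\le n$. This does not change the zero set, so we may assume that all degrees equal $d$. Put
$$\delta=\frac1{1000n},\qquad N=\frac{10^4n^2d^{n+1}}{\delta},\qquad M_1=3mNM(nN)^d,$$
$$\lambda_1=n\log(8N)+\log M_1+d\log(nM_1^n).$$
Choose powers of two $\tau$ and $S$, and an integer $\beta$, such that
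$$\log(1/\tau)\ge\lambda_1/\delta,\qquad \log S\ge4n\log(4M_1/\tau),\qquad 2dM_12^{-\beta}\le\tau/2 .$$
All these numbers can be taken of polynomial bit size, with $\beta$ polynomially bounded. At level $j$ below we set $X_{j+1}=\dots=X_n=0$, and pad vectors with zeros.

---

**Algorithm 2** Approximating the codimension

Repeat the following round ten times.

1. Choose a lower unitriangular $n\times n$ matrix $U$ whose entries below the diagonal are uniform in $[N]$. Choose $a_{il}\in[N]$ and $\omega\in\Omega_N$ uniformly.
2. Set $g_l(X)=f_l(UX)$, and $F_i=\sum_la_{il}g_l$ for $i\le n$.
3. For $j=1,\dots,n$, run Algorithm 1 on $F_1,\dots,F_{j-1}$ at level $j$, with direction $\omega$ and a fresh random start root. Level $j$ *passes* if the output $y$ satisfies $|g_l(\hat y)|\le\tau$ for all $l$.

Return $j-1$ for the least level $j$ that passed in any round. If none passed, return $n$.

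---

**Theorem M2.** *Let $c$ be the codimension of the common zero set of $f_1,\dots,f_m$ in $\mathbb C^n$. Algorithm 2 runs in time $\mathsf{poly}(n,m,d,\log M)$. With probability at least $2/3$, its output $\widetilde c$ satisfies $c\le\widetilde c\le dc$.*

*Proof.* The running time follows from Theorem 5.1. For correctness, consider one round. Put $t=1/(\omega S)$ and
$$E_i=F_i+t\,(X_i^d-X_{i+1}^d),\qquad\text{where }X_{n+1}=0.$$
Let $r_j(t)$ be the resultant of $E_1,\dots,E_j$ at level $j$, viewed as a polynomial in $t$, and let $r_0=1$. For all $|t|\le1$, the forms $E_i$ and $g_l$ have $1$-norm at most $M_1$.

Suppose $\omega$ is admissible at level $j$. Then $r_{j-1}(t)\neq0$, and $E_1,\dots,E_{j-1}$ have a set $Z_j$ of $d^{j-1}$ simple roots. Call $x(\omega,\zeta)$ the *ideal root*. It is uniform in $Z_j$. The Poisson formula gives
$$r_j(t)=r_{j-1}(t)^d\prod_{x\in Z_j}E_j(\bar x),\qquad E_j(\bar x)=\sum_la_{jl}g_l(\bar x)+t. \tag{7.1}$$
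If Algorithm 1 succeeds, then by (3.1) the values $g_l(\hat y)$ are within $\tau/2$ of the values $g_l(\hat x)$ at the ideal root $x$.

**Levels $j\le c$ rarely pass.** A generic $j$-dimensional subspace meets the zero set only in the origin. On such a subspace, $j$ generic combinations of the $f_l$ have no common nonzero root. The first $j$ columns of unitriangular matrices span a Zariski dense family of subspaces. Hence $r_j(0)$ is a nonzero polynomial in $(U,a)$, of degree at most $2nd^n$.

Apply the Schwartz–Zippel lemma, and then Lemma 3.3(b). Except with probability $4nd^n/N\le\delta$, the number $r_j(0)$ is a nonzero Gaussian integer and
$$|r_j(t)|\ge(8N)^{-jd^{j-1}}.$$
When $\omega$ is admissible, Lemma 3.2(b) then shows that the nonnegative quantity $\log(M_1/|E_j(\hat x)|)$ has average at most $\lambda_1$ over $Z_j$.

If Algorithm 1 succeeds and level $j$ passes, the ideal root satisfies $|E_j(\hat x)|\le2mN\tau+|t|\le M_1\tau$. By Markov's inequality, this has probability at most $\lambda_1/\log(1/\tau)\le\delta$. Adding the failure probability of Algorithm 1, level $j$ passes with probability at most $3\delta$.

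Over all rounds and levels, we get $\widetilde c\ge c$ except with probability $30n\delta=0.03$.

**Some level $j\le dc+1$ passes.** If $dc\ge n$, the upper bound on $\widetilde c$ is automatic. So let $k=dc+1\le n$, and put $Y=\log(1/|t|)\ge\log S$.

At level $k$, the forms $F_1,\dots,F_k$ vanish on a cone of codimension at most $c$. By Lemma 6.1, $r_k$ is divisible by $t^{d^{k-1}}$. Lemma 3.2(a) and the maximum principle give
$$|r_k(t)|\le\big(|t|M_1^k\big)^{d^{k-1}}.$$
If $\omega$ is admissible at all levels up to $k$, we can take logarithms in (7.1) and telescope:
$$\sum_{j=1}^k\ \mathop{\mathbb E}_{x\in Z_j}\log\frac1{|E_j(\bar x)|}\ \ge\ Y-k\log M_1\ \ge\ \frac{3Y}4 . \tag{7.2}$$

The set $Z_j$ does not depend on the coefficients $a_{jl}$ of $F_j$. Fix $x\in Z_j$, and choose $l$ maximizing $|g_l(\bar x)|$. Given the other coefficients, at most one value of $a_{jl}$ makes $|E_j(\bar x)|<|g_l(\bar x)|/2$. By a union bound, except with probability $nd^n/N\le\delta$,
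$$\max_l|g_l(\bar x)|\le2|E_j(\bar x)|\qquad\text{for all }j\le k,\ x\in Z_j. \tag{7.3}$$
Admissibility at all these levels and (7.3) hold together with probability at least $0.998$. Assume that they do.

By (7.1) and (7.3), $|t|\le3mN|E_j(\bar x)|$. Hence $\log(1/|E_j(\bar x)|)\le2Y$ for every root. Call $x\in Z_j$ *small* if $|E_j(\bar x)|\le2^{-Y/(4n)}$, and let $p_j$ be the fraction of small roots. Then (7.2) implies
$$\frac Y4+2Y\sum_{j\le k}p_j\ge\frac{3Y}4,\qquad\text{so}\qquad\sum_{j\le k}p_j\ge\frac14 .$$
The start roots at different levels are independent. Some ideal root is therefore small with probability at least $1-e^{-1/4}>0.22$.

At a small root, (7.3) gives $|g_l(\hat x)|\le|g_l(\bar x)|\le\tau/2$ for all $l$. That level passes unless Algorithm 1 fails, and the total probability of such a failure is at most $n\delta=0.001$. So in each round some level $j\le k$ passes with probability at least $0.2$.

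All ten rounds fail with probability less than $0.11$. Together with the first part, this proves the theorem. ∎

**Theorem M3.** *Suppose $c<n/d$. In randomized time $\mathsf{poly}(n,m,d,\log M,\log(1/\varepsilon))$, one can find, with probability at least $2/3$, a vector $z\ne0$ with $|f_l(z)|\le\varepsilon\|z\|^{\deg f_l}$ for all $l$.*

*Proof.* Run Algorithm 2 with the additional requirement $\tau\le\varepsilon(nN)^{-nd}$. Since $dc+1\le n$, some level passes with probability at least $0.89$. Let $y$ be the output at that level, and put $z=U\bar y$. Cramer's rule gives $\|U^{-1}\|\le(nN)^n$. Hence
$$|f_l(z)|=|g_l(\bar y)|\le\tau\|\bar y\|^d\le\varepsilon\|z\|^d .$$
For an original form of lower degree, apply this bound to $X_i^{d-\deg f_l}f_l$, where $|z_i|=\|z\|$. ∎

# Appendix

# A Missing Proofs for Section 3

*Proof of Lemma 3.2.* (a) By homogeneity, assume $\|P_i\|_1\le1$ for all $i$. Consider
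$$p(z)=\operatorname{Res}(X_1^{e_1}+zP_1,\dots,X_{n+1}^{e_{n+1}}+zP_{n+1}).$$
For $|z|<1$ these forms have no common nonzero root. Indeed, if $|X_i|=\|X\|=1$, the $i$-th form has modulus at least $1-|z|$. Thus $p(0)=1$ and $p$ has no zero in the open unit disc. Its leading coefficient therefore has modulus at most $1$. If $\operatorname{Res}(P_1,\dots,P_{n+1})$ is nonzero, it is this leading coefficient.

(b) Let $L$ be a linear form whose coefficients are independent and uniform on the unit circle. Jensen's formula, applied to the coefficient of a largest coordinate, gives $\mathbb E\log|L(\bar x)|\ge\log\langle x\rangle$. By the Poisson formula and part (a),
$$\log|R|+\sum_{x\in Z}\log\langle x\rangle\le\mathbb E\log|\operatorname{Res}(P_1,\dots,P_n,L)|\le D\log\big((n+1)A^n\big).$$
Now use $\operatorname{Res}(P_1,\dots,P_n,P)=\big(R\prod_x\langle x\rangle\big)^e\prod_xP(\hat x)$. ∎

*Proof of Lemma 3.3.* Consecutive arguments of elements of $\Omega_N$ differ by at least $1/(2N)$, which gives (a).

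For (b), take $\theta=1/(4N)$. Except with probability $2e/N$, every zero $b$ of $p$ makes an angle greater than $\theta$ with $\omega$. Then $|1-r\omega/b|\ge\sin\theta\ge1/(8N)$ for all $r\geq0$. Multiply these bounds over the zeros. ∎

*Proof of Lemma 3.4.* Put $\Lambda=4d^2SM(2B)^d$. On the region $|s-s^*|\le1$, $\|x-x^*\|\le1$, both $\partial_sH$ and $\partial_xH$ have norm at most $\Lambda$. Moreover, $\partial_xH$ is $2\Lambda$-Lipschitz in $(s,x)$ there. By Cramer's rule, $\|\partial_xH(s^*,x^*)^{-1}\|\le nB\Lambda^{n-1}$. All these constants are at most $\Gamma$.

Let $y$ be within $\rho$ of $x^*$, and put $C=\partial_xH(s^*,y)$. Then $\|C^{-1}\|\le2\Gamma$. For $|s-s^*|\le\rho^2$, consider
$$\Phi_s(x)=x-C^{-1}H(s,x).$$
On the ball of radius $\rho$ about $x^*$, its derivative has norm at most $2\Gamma\cdot2\Gamma\rho\le1/2$. Also,
$$\|\Phi_s(x^*)-x^*\|\le2\Gamma^2\rho^2\le\rho/4 .$$
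So $\Phi_s$ contracts this ball into the ball of radius $3\rho/4$. Its unique fixed point is a uniform limit of holomorphic functions of $s$.

To compute the fixed point, iterate $\Phi_s$ from $y$ for $\beta+2$ steps, rounding each iterate to accuracy $\min(\rho,2^{-\beta})/4$. The iterates stay in the ball, and the final error is at most $2^{-\beta}$. ∎

*Proof of Lemma 3.5.* Write $z_j=j\gamma$. Let $p_0$ interpolate $\varphi$ exactly at these nodes. Hermite's formula gives
$$\varphi(1)-p_0(1)=\frac1{2\pi\mathrm i}\oint_{|z|=4}\frac{\varphi(z)}{z-1}\prod_{j=0}^{T-1}\frac{1-z_j}{z-z_j}\,dz .$$
The right side has norm at most $\frac43B\,3^{-T}$. Each Lagrange basis polynomial has modulus at most $\gamma^{-T}$ at $1$. Hence $\|p(1)-p_0(1)\|\le T\gamma^{-T}\xi$. ∎

# B Missing Proofs for Section 4

## B.1 Proof of Lemma 4.1

The roots of $H_s$ form a $D$-sheeted covering of the complement of the zeros of $Q$. We first show that near a zero $b$, at most $2\operatorname{ord}_bQ$ sheets fail to extend to regular branches.

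By Puiseux's theorem, the sheets near $b$ split into cycles. A cycle of length $\mu$ has a parametrization $s=b+u^\mu$, $X=V(u)$ in homogeneous coordinates. Here $V$ is holomorphic near $0$, and we may assume that $V_j\equiv1$ for some $j$. The points $V(\theta u)$ with $\theta^\mu=1$ are distinct for small $u\ne0$. Let $w$ be the order of vanishing of $W_{b+u^\mu}(V(u))$ at $u=0$.

**Claim B.1.** *We have $w\ge\mu-1$.*

*Proof.* This is a form of the classical bound for the different. Let $h(s,y)$ be the system $H_s$ in the chart $X_j=1$, and let $y(u)$ be the remaining coordinates of $V(u)$. Define the polynomial matrix
$$C(s,y,y')=\int_0^1\partial_yh\big(s,y'+r(y-y')\big)\,dr .$$
It satisfies $h(s,y)-h(s,y')=C(s,y,y')(y-y')$, and $C(s,y,y)=\partial_yh(s,y)$.

Consider the holomorphic function $P(u,u')=\det C(b+u^\mu,y(u),y(u'))$. If $\theta^\mu=1$ and $\theta\ne1$, then $y(u)$ and $y(\theta u)$ are distinct roots of the same system. Hence $P$ vanishes on each of the $\mu-1$ lines $u'=\theta u$, and is divisible by the product of their equations. It follows that $\det\partial_yh=P(u,u)$ has order at least $\mu-1$ along the cycle.

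By Euler's identity, the $n\times(n+1)$ Jacobian matrix of $H_s$ annihilates $V(u)$. Cramer's rule gives $J_s(V)=\pm V_{n+1}\det\partial_yh$. The claim follows. ∎

As $s\to b$, each of the $\mu$ roots in this cycle has $|W_s(\hat x)|=\Theta(|s-b|^{w/\mu})$. Lemma 3.2(b) bounds $|Q(s)|$ by a constant times $\prod_x|W_s(\hat x)|$. Therefore
$$\sum_{\text{cycles}}w\le\operatorname{ord}_bQ .$$
If $w=0$, then $\mu=1$, and both $V_{n+1}$ and $J_s(V)$ are nonzero at $u=0$. Such a sheet is regular at $b$. Every other cycle has $\mu\le w+1\le2w$. This proves the local bound.

Now choose a point of the disc that is neither a zero of $Q$ nor collinear with two distinct zeros. From each zero in the disc, remove the ray pointing away from this point. What remains is star-shaped and carries $D$ branches. At most $2\nu$ of them fail to be regular at some zero. Each of the others is single-valued near the start of every slit, so it extends across every slit. It is therefore a regular branch on the whole disc. ∎

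## B.2 Proof of Lemma 4.3

We bound three sources of failure.

**The ray.** Apply Lemma 3.3(b) to $Q$, and recall that $|Q(0)|\ge1$. Except with probability $2qD/N\le2q\eta<\delta/3$, the direction $\omega$ is admissible and
$$\log|Q(s_k)|\ge-qD\log(8N)\qquad\text{for all }k. \tag{B.1}$$

**Irregular branches.** Suppose a zero $b$ of $Q$ lies in $\Delta_k$. Then its angle with $\omega$ is at most $10\eta$. By Lemma 3.3(a), this has probability at most $41\eta$. Also $1-9\eta<|b/s_k|<1+9\eta$, which holds for at most $20$ values of $k$.

For admissible $\omega$, continuation to $s_k$ is a bijection on roots. By Lemma 4.1, the probability that $\omega$ is admissible but $\zeta$ violates the first condition of Definition 4.2 is at most
$$\frac2D\cdot qD\cdot20\cdot41\eta=1640\,q\eta<\delta/3 .$$

**Size and conditioning.** Fix $\omega$ satisfying (B.1), and fix $k<K$. On $\Delta_k$ we have $|s|\le2S$. Thus $\|H_{s,i}\|_1\le A$ and $\|W_s\|_1=\|J_s\|_1\le A'$. For a root $x$ of $H_s$, define
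$$\psi=\log\frac{A'}{|W_s(\hat x)|}=\log A'-\log|J_s(\bar x)|+(\deg W_s)\log\langle x\rangle .$$
The first expression shows that $\psi\ge0$. The second shows that $\psi$ is subharmonic along every regular branch.

Whenever $Q(s)\neq0$, Lemma 3.2(b) bounds the sum of $\psi$ over all roots by
$$D\log A'+ndD\log\big((n+1)A^n\big)-\log|Q(s)| .$$
The same bound holds for the sum over the branches that are regular on $\Delta_k$. Average it over the circle of radius $8\eta|s_k|$ about $s_k$. Since $\log|Q|$ is subharmonic, (B.1) shows that the circle averages of these branches sum to at most $D\lambda$.

A nonnegative subharmonic function is bounded on the disc of half the radius by three times its circle average. Put $L=9K\lambda/\delta$. By Markov's inequality, at most $3D\lambda/L=D\delta/(3K)$ regular branches have $\psi>L$ somewhere on $|s-s_k|\le4\eta|s_k|$. Summing over $k$, this affects at most a $\delta/3$ fraction of the start roots.

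Finally, suppose $\psi\le L$. Since $|W_s(\hat x)|=|J_s(\hat x)|/\langle x\rangle\le A'/\langle x\rangle$, we get $\langle x\rangle\le2^L\le B$. Also $|J_s(\bar x)|\ge|W_s(\hat x)|\ge2^{-L}\ge1/B$. This is the second condition of Definition 4.2. ∎

# C Missing Proofs for Section 5

*Proof of Theorem M1.* We may decrease $\delta$ to the reciprocal of an integer. Write $t=1/(\omega S)$. The roots of $H_{\omega S}$ are those of $F+tG$.

(a) Every such root satisfies $|F_i(\hat x)|\le2|t|\le2/S$. Choose $S\ge4/\varepsilon$, and choose $\beta$ with $2dM2^{-\beta}\le\varepsilon/2$. If Algorithm 1 returns $y$, output $z=\bar y$. The claim follows from Theorem 5.1 and (3.1).

(b) Put $\delta'=\delta/3$ and $N'=D/\delta'$. Take $X_{n+1}+\sum_{i\le n}a_iX_i$ as a new last coordinate, with the $a_i$ uniform in $[N']$. With probability at least $1-\delta'$, it vanishes at no root. The coordinate change and its inverse have norm at most $C=1+nN'$, and $\log M$ grows by at most $d\log C$. So we may assume that all roots have the form $\bar x$, provided we achieve accuracy $\varepsilon/C^2$.

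The $D$ roots are simple, by Bézout's theorem. Let $J=\det(\partial F_i/\partial X_j)_{i,j\le n}$ and $W=X_{n+1}J$. Then $\operatorname{Res}(F,W)$ is a nonzero Gaussian integer. Put $A'=(ndM)^n$. By Lemma 3.2(b), the nonnegative quantity $\log(A'/|W(\hat x)|)$ has average at most
$$\lambda'=\log A'+nd\log\big((n+1)M^n\big)$$
over the roots. Put $B'=2^{\lceil\lambda'/\delta'\rceil}$. By Markov's inequality and the last paragraph of Appendix B.2, all but $\delta'D$ roots satisfy $\langle x\rangle\le B'$ and $|J(\bar x)|\ge1/B'$. Call these roots *good*.

Apply Lemma 3.4 to $F+tG$ at $t=0$. By its uniqueness statement, good roots are more than $\rho(1,B')$ apart. Let
$$\rho'=\min\big(\rho(1,B')/3,\ \varepsilon/(2C^2)\big),$$
and take $S\ge\rho'^{-2}$. By the lemma, each good root has a root of $F+tG$ within distance $\rho'$. These partners are distinct.

For admissible $\omega$, extend this assignment to a bijection between the roots of $F$ and those of $F+tG$. Under this bijection, $x(\omega,\zeta)$ corresponds to a uniformly random root of $F$, which is good with probability at least $1-\delta'$. Run Algorithm 1 with failure probability $\delta'$ and $2^{-\beta}\le\rho'$. Its output is then within $2\rho'\le\varepsilon/C^2$ of that root. The total failure probability is at most $3\delta'=\delta$. ∎

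# D Missing Proofs for Section 6

For a nonzero polynomial $\Phi$ on the space of systems, let $\operatorname{mult}_F\Phi$ be the minimum over $E$ of the order of $\Phi(F+tE)$ at $t=0$. This quantity is additive under products and is at most $\deg\Phi$. We must bound $\operatorname{mult}_F\operatorname{Res}$ from below. To do so, we construct a determinant that is almost a power of the resultant.

Fix $k$ and $d$, let $\ell$ be a large integer, and put $h=d(\ell+k)$. Let $\mathcal A=\{\alpha\in\mathbb N^k:|\alpha|=h\}$. Write each $\alpha\in\mathcal A$ as $\alpha=du+v$ with $0\le v_i<d$, and define
$$P_\alpha(F)=X^v\,F_1^{u_1}\cdots F_k^{u_k}.$$
This is a form of degree $h$, and $\ell\le|u|\le h/d$.

Let $\Phi(F)$ be the determinant of the coefficient vectors of the $P_\alpha(F)$ in the monomial basis. It equals $1$ when $F_i=X_i^d$, so it is a nonzero polynomial. Its degree is at most $|\mathcal A|\,h/d$.

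**Claim D.1.** *If $F$ vanishes on an irreducible cone $Z$ of codimension $c$, then*
$$\operatorname{mult}_F\Phi\ \ge\ \sum_{\alpha\in\mathcal A}\max(0,\ \ell-\alpha_1-\dots-\alpha_c).$$

*Proof.* Let $V_j$ be the space of forms of degree $h$ that vanish to order at least $j$ at every point of $Z$. Some $k-c$ coordinates are algebraically independent on $Z$. The claimed bound is symmetric, so assume that they are the last ones.

Suppose $P\in V_j$ has degree less than $j$ in $X_1,\dots,X_c$. Fix the other coordinates at a point in the projection of $Z$. The resulting polynomial has degree less than $j$ and a zero of order at least $j$, so it vanishes identically. The projection is dense, and hence $P=0$. It follows that
$$\operatorname{codim}V_j\ge\#\{\alpha\in\mathcal A:\alpha_1+\dots+\alpha_c<j\}. \tag{D.1}$$

Choose a basis adapted to $V_0\supseteq V_1\supseteq\dots\supseteq V_\ell$. For $i\le\ell$, every term in the coefficient of $t^i$ in $P_\alpha(F+tE)$ contains at least $\ell-i$ factors from $F$. That coefficient therefore lies in $V_{\ell-i}$.

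Consequently, for a basis vector in $V_j\setminus V_{j+1}$ with $j<\ell$, the corresponding coordinate of every $P_\alpha(F+tE)$ is divisible by $t^{\ell-j}$. So $\Phi(F+tE)$ has order at least
$$\sum_{j<\ell}(\ell-j)\dim(V_j/V_{j+1})=\sum_{j=1}^{\ell}\operatorname{codim}V_j .$$
Substituting (D.1) proves the claim. ∎

*Proof of Lemma 6.1.* Every system with zero resultant vanishes on a line, which has codimension $k-1$. By Claim D.1, $\Phi$ has multiplicity at least
$$a=\sum_{j=1}^{\ell}\binom{j+k-2}{k-1}=\binom{\ell+k-1}{k}$$
at every point of the hypersurface $\operatorname{Res}=0$. Since the resultant is irreducible, $\Phi=\operatorname{Res}^a\cdot\,\Theta$ for some polynomial $\Theta$.

As $\ell\to\infty$, we have
$$|\mathcal A|=\frac{(d\ell)^{k-1}}{(k-1)!}\big(1+O(1/\ell)\big),\qquad a=\frac{\ell^k}{k!}\big(1+O(1/\ell)\big).$$
The resultant has degree $kd^{k-1}$. Hence
$$\deg\Theta\le|\mathcal A|(\ell+k)-a\,kd^{k-1}=O(\ell^{k-1}).$$

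Now let $F$ be as in the lemma. Apply Claim D.1 to a component of codimension at most $c$. Each $\alpha_i$ has average $h/k$ over $\mathcal A$, so
$$a\cdot\operatorname{mult}_F\operatorname{Res}+\deg\Theta\ \ge\ \operatorname{mult}_F\Phi\ \ge\ |\mathcal A|\Big(\ell-\frac{ch}k\Big).$$
Divide by $a$ and let $\ell\to\infty$. This gives
$$\operatorname{mult}_F\operatorname{Res}\ \ge\ kd^{k-1}\Big(1-\frac{cd}k\Big)=(k-dc)\,d^{k-1}.\qquad∎$$
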